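\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\def\bC{\mathbb C}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bP{\mathbb P}
\def\p{\partial}\def\G{\Gamma}\def\z{\zeta}\def\f{\varphi}
\def\V{{\cal V}}\def\W{{\cal W}}\def\E{{\cal E}}\def\F{{\cal F}}
\def\O{{\cal O}}\def\TC{{\cal T}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{Abelian solutions of arbitrary level: Novikov's conjecture and integrable systems on abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $d$-dimensional abelian variety without extra endomorphisms and with at least $2d$ moduli, which carries a solution of the KP equation of any level that is abelian in both space variables, is isogenous to a Jacobian. The bound $2d$ is sharp for $d\ge7$. We also construct systems of Calogero--Moser type with arbitrarily many integrals on every abelian surface.
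\end{abstract}

\section{Introduction}

The main purpose of this paper is to find out which abelian varieties $X=\bC^d/\Lambda$ carry a meromorphic function that solves the Kadomtsev--Petviashvili (KP) equation
\begin{equation}\label{kp}
\tfrac34u_{yy}=\p_x\bigl(u_t-\tfrac14u_{xxx}+\tfrac32uu_x\bigr).
\end{equation}
By a theta-function on $X$ we mean an entire function with a non-zero divisor such that $\tau(z+\lambda)=e^{a_\lambda\cdot z+b_\lambda}\tau(z)$ for $\lambda\in\Lambda$. The class of the divisor, or \emph{level}, is arbitrary. Following Krichever and Shiota \cite{KS1,KS2}, a family of solutions
\begin{equation}\label{ab}
u=-2\p_x^2\ln\tau(Ux+z,y,t),\qquad z\in\bC^d,\quad 0\ne U\in\bC^d,
\end{equation}
is called \emph{abelian} if $\tau(\cdot,y,t)$ is a theta-function holomorphic in $y,t$, with $a_\lambda$ independent of $y,t$. We say that it is \emph{abelian in $x$ and $y$} if, in addition, $\tau(z,y,t)=\tau(z+Vy,0,t)$ for some $V\in\bC^d$.

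The basic examples are due to Krichever \cite{Kr77}. Let $C$ be a smooth projective curve, $P\in C$, and $k^{-1}$ a local parameter at $P$. Let $U_n\in H^1(C,\O)=T_0J(C)$ be the class of $k^n$, and let $\theta$ be the Riemann theta-function of $C$. Then, with a suitable constant,
\begin{equation}\label{kr}
u=-2\p_x^2\ln\theta(U_1x+U_2y+U_3t+Z)+{\rm const}
\end{equation}
solves (\ref{kp}) for all $Z$. Novikov conjectured, and Shiota \cite{Sh} proved, that no other indecomposable principally polarized abelian variety has a Riemann theta-function with this property. Krichever's proof of Welters' trisecant conjecture \cite{Kr06,Kr10} strengthened this result. There is now also an algebro-geometric proof of Novikov's conjecture \cite{ACP,HJ}, and the related $\G_{00}$ conjecture has been proved \cite{GS}. All these characterizations are stated in terms of a principal polarization.

At higher level much less is known. Krichever and Shiota showed that abelian solutions of the KP equation \cite{KS1} and, under genericity assumptions, of the $2D$ Toda lattice \cite{KS2} come from a possibly singular curve $\G$ with $X\subset J(\G)$, provided $U$ generates $X$. This leaves open which $X$ occur: the genus of $\G$ is not controlled, and every abelian variety is isogenous to a subvariety of a Jacobian. Proper subvarieties do occur, for example for elliptic solitons \cite{Kr80} and for Prym varieties of ramified covers. The problem of describing the moduli of proper subvarieties tangent to the first KP flows was raised by Donagi and Previato \cite{DP}.

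Let $\mu(X)$, the \emph{number of moduli} of $X$, be the least transcendence degree over $\bQ$ of a field of definition of $X$. It is an isogeny invariant. In each moduli space of polarized abelian varieties, the locus $\mu\le m$ is a countable union of subvarieties of dimension at most $m$. Our first result has no hypothesis on the level or on the divisor of $\tau$.

\begin{theo}\label{main}
Let $X$ be an abelian variety of dimension $d$ such that

(i) $\End X=\bZ$;

(ii) $\mu(X)\ge2d$.

\noindent
Let $u$ be a solution of the KP equation on $X$ that is abelian in $x$ and $y$. Then there exist a smooth pointed curve $C$ of genus $d$, an isogeny $j\colon X\to J(C)$ and a point $\z\in J(C)$ such that $dj(U)=U_1$, $dj(V)=U_2$, and $u$ is given by (\ref{kr}) with $Z=j(z)+\z$.

For every $d\ge7$ this becomes false if $2d$ is replaced by $2d-1$.
\end{theo}

\begin{cor}\label{cor}
Let $X$ satisfy (i) and (ii), and let $f$ be a non-constant meromorphic function on $X$ such that $f(Ux+Vy+Wt+z)$, with $U\ne0$, solves the KP equation. Then $X$ is isogenous to a Jacobian and the solution is (\ref{kr}). In particular, a very general abelian variety of dimension $d\ge4$, of any polarization type, carries no such function.
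\end{cor}

The geometric statement behind Theorem \ref{main} is uniform in the genus.

\begin{theo}\label{geo}
Let $(C,P)$ be a smooth pointed curve, and let $X\subset J(C)$ be an abelian subvariety of dimension $d$ satisfying (i) and (ii). If $U_1,U_2\in T_0X$, then $X=J(C)$.
\end{theo}

The proof takes place on the base of a family of triples $(C,P,X)$. There the line $\bC U_1$ defines a nef class $h$ with $h^{2d-1}\neq0$ and $h^{2d}=0$. On a base of dimension at least $2d$ this forces the curve to break at $P$ into several parts. The condition on $U_2$ makes $X$ break accordingly. The differentials annihilating $T_0X$ then decay at $P$ faster than the semipositivity of the Hodge bundle permits.

The null foliation of $h$ is a variant of the foliations by real-normalized differentials of Grushevsky and Krichever \cite{GK}. The use of the Ax--Schanuel theorem to find its rank follows the work on Betti maps in \cite{ACZ,Gao}.

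Our second purpose concerns solutions that are abelian in $x$ only. For $d=1$ their poles move according to the elliptic Calogero--Moser system \cite{Kr80}. It was suggested in \cite{KS1,KS2}, and again in \cite{KrICM}, that similar integrable systems might exist on spaces of higher level theta-functions when $d>1$. The equation of motion of the divisor $\TC_y=\{\tau(\cdot,y,0)=0\}$ is known \cite[Lemma 3.1]{KS1}. At a simple zero $x=q(y)$ it reads
\begin{equation}\label{cm}
\p_y^2q=2w,\qquad\hbox{where}\quad u=\frac2{(x-q)^2}+v+w\,(x-q)+\cdots.
\end{equation}
What is needed is a family of spectral curves with many moduli for \emph{fixed} $X$ and $U$. We construct such families explicitly for $d=2$.

\begin{theo}\label{surf}
Let $X$ be an abelian surface, $U\in\bC^2$ and $n\ge1$.

(a) Suppose that $\bC U$ is Zariski dense in $X$. Then there are smooth pointed curves $(C_c,P,k^{-1})$ of genus $3n$, parameterized by $c$ in an open subset of $\bC^n$, and homomorphisms $j\colon X\to J(C_c)$ with finite kernel such that $dj(U)=U_1$. The pointed curves $(C_c,P)$ have $n-1$ moduli, and $j^*\Theta$ is $n$ times a polarization independent of $n$.

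(b) Distinct points of the $4n$-dimensional manifold of pairs $(c,\z)$, $\z\in J(C_c)$, give distinct trajectories $\TC_y=\{\theta(j(z)+U_2y+\z)=0\}$ of (\ref{cm}). A general one is determined by its initial position and velocity. Thus the $n$ components of $c$ are integrals of motion, and the flow is linear on their level sets.

(c) If $\bZ U$ is Zariski dense in $X$, then (a) holds with two marked points $P_\pm$ and the condition $j(U)=P_+-P_-$.
\end{theo}

The curves in (c) are spectral curves of abelian solutions of the $2D$ Toda lattice in the sense of \cite{KS2}. They play the role of the Ruijsenaars--Schneider curves. Integrability here means linearization on compact tori. These tori have more than half the dimension of the phase space, and no symplectic structure is claimed.

We do not prove analogues of Theorem \ref{main} for the discrete equations. Nor do we decide whether a very general abelian variety of large dimension has solutions that are abelian in $x$ alone.

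\section{Families of spectral curves}

In this section and the next we assume that $(C,P,X)$ satisfies the hypotheses of Theorem \ref{geo} and that $X\ne J(C)$, and we derive a contradiction. Let $g$ be the genus of $C$.

Abelian subvarieties of $J(C)$ are defined over any algebraically closed field of definition of $C$. Hence $(C,P,X)$ is a member of a family of such triples over a smooth irreducible variety $S$, generically finite over its image in ${\cal M}_{g,1}$. The period map of $X$ has generic rank $\mu\ge2d$, so $N:=\dim S\ge2d$. A very general member has $\End X=\bZ$.

\subsection{The curvature of the first flow}

Let $H=H_1(X,\bC)$, with the symplectic form given by the induced polarization.

\begin{lem}\label{mono}
The generic Hodge group and the algebraic monodromy group of the family of the varieties $X$ are both equal to $\Sp(H)$.
\end{lem}
{\it Proof.} Since $\End X=\bZ$, the generic Hodge group is semisimple and $H$ is irreducible. Thus $H=H_1\otimes\cdots\otimes H_s$, with one factor for each simple factor of the group over $\bC$. The Hodge grading has two eigenvalues, so it involves exactly one factor. By minimality the group is $\bQ$-simple, and all $H_i$ have the same dimension $m$. The associated Hermitian domain has dimension at least $\mu\ge2d=m^s$ and at most $m^2/4$. Hence $s=1$.

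By the classification in \cite[1.3.9]{De}, two symplectic cases remain besides $\Sp(H)$. One is $\Lambda^r\bC^{2r}$ with $r\ge3$, whose domain has dimension $2r-1$. The other is a spin or half-spin representation of ${\rm Spin}(r,2)$ with $r\ge5$, whose domain has dimension $r$. In both cases this is less than $\dim H$, so the group is $\Sp(H)$. The connected monodromy group is normal in it \cite{An}, and it is non-trivial because the period map is not constant. The lemma is proved.

\medskip
The vectors $U_1$ span a holomorphic line subbundle of the bundle of spaces $T_0X$. For a local generator $U$ of it put $\Omega=dd^c\ln\|U\|^2$, using the Hodge norm.

\begin{lem}\label{rank}
The form $\Omega$ is semipositive, and its maximal rank is at least $2d-1$.
\end{lem}
{\it Proof.} A local rational symplectic basis gives a period matrix $\Pi$ and presents $H\to T_0X$ as $(n,m)\mapsto n+\Pi m$. Let $F\subset H$ be the kernel of this map and $F'$ the preimage of $\bC U$. These are algebraic subbundles of the Gauss--Manin bundle, of ranks $d$ and $d+1$.

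Put $Y={\rm Im}\,\Pi$ and $a=Y^{-1}\bar U$, so that $\phi:=\|U\|^2=a\cdot U$. For a holomorphic derivative $\p$ put $\xi=\p U-(\p Y)\bar a$ and $\eta=(\p Y)a$, where $\p Y=\p\Pi/2i$. Differentiation gives
\begin{equation}\label{levi}
\p\bar a=Y^{-1}\xi,\qquad \p a=-Y^{-1}\eta,\qquad \p\phi=a\cdot\xi,\qquad
\bar\p\p\phi=\|\xi\|^2+\|\eta\|^2 .
\end{equation}
The Cauchy--Schwarz inequality now shows that $\Omega\ge0$.

Suppose that the maximal rank $r$ is less than $2d-1$. On the open set where it is attained, the kernel of the closed form $\Omega$ is a foliation with complex leaves of dimension $N-r$. Take a small piece $L$ of a leaf through a Hodge generic point at which the period map has rank $\mu$. On $L$ the function $\ln\phi$ is pluriharmonic, so we may rescale $U$ to have $\phi=1$ there. By (\ref{levi}), $\xi=\eta=0$ along $L$, and therefore $a$ and $\Pi a$ are constant on $L$. The constant vector $\alpha=(-\Pi a,a)\in H$ satisfies on $L$
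$$
\alpha\in F,\qquad \bar\alpha\in F',\qquad \langle\alpha,\bar\alpha\rangle\ne0 .
$$
Indeed, $\bar\alpha$ maps to $2iU$, and the product is $\pm2i\phi$.

We use the Ax--Schanuel theorem in the following form \cite[Theorem A]{BCFN}. Consider a flat algebraic principal bundle whose differential Galois group is its structure group $G$, assumed semisimple. Suppose that an irreducible analytic subset $L'$ of a horizontal leaf lies in an algebraic subvariety of dimension less than $\dim L'+\dim G$. Then the projection of $L'$ lies in an irreducible subvariety of the base over which the Galois group is smaller than $G$.

By Lemma \ref{mono} this applies to the bundle of symplectic frames $\gamma$ of $H$, with $G=\Sp(H)$. This group acts transitively on the $(4d-1)$-dimensional variety of pairs of vectors with a given non-zero product. The pairs lying in $F\times F'$ form a subvariety of dimension $2d$. So the conditions $\gamma\alpha\in F$, $\gamma\bar\alpha\in F'$ define an algebraic set of dimension
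$$
N+\dim G-(2d-1)<\dim L+\dim G,
$$
and this set contains a horizontal lift of $L$. Hence $L$ lies in a subvariety $S'$ with smaller algebraic monodromy. Since $S'$ contains a Hodge generic point, its connected monodromy group is normal in $G$ by \cite{An}, and is therefore trivial. Thus the period map is constant on $L$. This gives $N-r\le N-\mu$, so $r\ge2d$, a contradiction.

\subsection{Intersection numbers}

Replace $S$ by an open subset of a finite cover. We may then assume that $S$ is the complement of a simple normal crossing divisor in a smooth projective variety $\bar S$, over which $(C,P)$ extends to a family of stable curves and $X$ to a semi-abelian scheme.

Homomorphisms of semi-abelian schemes over a normal base extend from dense open sets \cite[I.2.7]{FC}. So the orthogonal projector $e\in\End J(C)\otimes\bQ$ onto $X$ extends, and it splits the Hodge bundle of the curves:
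$$
\E=\V\oplus\W .
$$
Here $\V$ is the Hodge bundle of $X$, and $\W\ne0$ is the annihilator of $T_0X$.

Let $\psi$ be the cotangent line at $P$. We use three known facts.

(F1) The bundle $\E$ is nef \cite{Fu}. Hence so is every quotient line bundle of $\V$ or $\W$.

(F2) The Hodge bundle $\V$ of a generically abelian semi-abelian scheme over a smooth projective base satisfies $c(\V)c(\V^*)=1$ in rational cohomology \cite{Mu,EV}.

(F3) The class $\psi$ is nef, and it is big on every subvariety of $\overline{\cal M}_{g,1}$ not contained in the boundary \cite[Theorem 0.4]{Ke}.

Let $\nu$ be the order to which the forms in $\W$ vanish at $P$ over the generic point of $S$. The hypothesis $U_1,U_2\in T_0X$ says that $\nu\ge2$. Evaluation at $P$ gives a map $\E\to\psi$ that kills $\W$, and the $\nu$-th jet gives a non-zero map $\W\to\psi^{\nu+1}$. After further blowing up, their images are line bundles of classes
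\begin{equation}\label{h}
h=\psi-\Delta,\qquad (\nu+1)\psi-\Delta',
\end{equation}
with effective divisors $\Delta$ and $\Delta'$. Both classes are nef by (F1). The dual of $h$ is a line subbundle $\ell\subset\V^*$ extending $\bC U_1$. Fix an ample class $A$ and put
$$
\gamma=h^{2d-1}A^{N-2d}.
$$
This is a class of curves which is non-negative on nef divisors and on effective divisors.

\begin{lem}\label{num}
We have $h\cdot\gamma=0$ and $\Delta\cdot\gamma>0$.
\end{lem}
{\it Proof.} Let $x_i$ be the Chern roots of $\V$, and put $p_\pm(T)=\prod(T\pm x_i)$. Since $h$ is a quotient of $\V$, and by (F2),
\begin{equation}\label{chern}
p_-(h)=0,\qquad p_+(T)p_-(T)=T^{2d}.
\end{equation}
Hence $h^{2d}=0$.

The $L^2$-norm on $\E$ is locally bounded below on $\bar S$, as one sees by integrating away from the nodes. So the local weights $\ln\|U\|^2$ of $h$ are bounded above, and they extend to plurisubharmonic functions. The volume of a line bundle is at least the mass of the top power of the absolutely continuous part of any positive current in its class \cite[Theorem 1.2]{Bo}. Thus, for a K\"ahler form $\Omega_A$ in the class $A$ and small rational $\epsilon>0$, Lemma \ref{rank} gives
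$$
(h+\epsilon A)^N\ge\int_S(\Omega+\epsilon\Omega_A)^N\ge c\,\epsilon^{N-2d+1},\qquad c>0.
$$
As $h^{2d}=0$, it follows that $A\cdot\gamma>0$. By (F3), $\psi$ is the sum of a positive multiple of $A$ and an effective $\bQ$-divisor. Therefore $\Delta\cdot\gamma=\psi\cdot\gamma>0$.

\begin{lem}\label{gen}
Let $D$ be a component of $\Delta$ with $D\cdot\gamma>0$, and let $X_0$ be the fibre of $X$ at a very general point of $D$. Then

(i) $X_0$ is an abelian variety whose simple factors are pairwise non-isogenous;

(ii) the line $\ell$ is not tangent to any proper abelian subvariety of $X_0$.
\end{lem}
{\it Proof.} We have $h^{2d-1}\ne0$ on $D$, and on any smooth projective variety generically finite over $D$. We pass to such varieties freely.

First, $c_d(\V)\ne0$ on $D$. Otherwise $p_+(T)$ would be divisible by $T$, and (\ref{chern}) would give $h^{2d-1}=0$.

If $X_0$ contained a torus, the residue at some node would give a non-zero map $\V|_D\to\O_D$. It would be surjective because $\V$ is nef, so $c_d(\V)$ would vanish. If $X_0$ had a repeated factor, then $\V|_D=\V_1^{\oplus2}\oplus\V_2$, where $\V_1$ is the Hodge bundle of that factor. By (F2) the top Chern class of $\V_1$ has square zero, and again $c_d(\V)=0$. This proves (i).

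If $\ell$ were tangent to an abelian subvariety of dimension $d'<d$, then $h$ would be a quotient of its Hodge bundle. Then (\ref{chern}) would give $h^{2d'}=0$. The lemma is proved.

\section{Degenerations of the spectral curve}

Fix a divisor $D$ as in Lemma \ref{gen}. The aim of this section is the inequality
\begin{equation}\label{key}
\ord_D\Delta'>(\nu+1)\ord_D\Delta .
\end{equation}
We restrict the family to a small disc with coordinate $s$, transversal to $D$ at a very general point $s=0$. All limits are taken as $s\to0$. For another treatment of degenerating differentials by Cauchy integrals see \cite{GKN}.

\subsection{Coordinates and normalized differentials}

All sections of the dualizing sheaf of the stable curve $C_0$ vanish at $P$. A smooth point of a nodal curve has this property exactly when it lies on a \emph{separating line}, that is, on a smooth rational component all of whose nodes are separating.

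Let $T$ be the connected component containing $P$ of the union of separating lines. The rest of $C_0$ consists of disjoint connected curves $C_1,\dots,C_r$, each attached to $T$ at one point $P_i$. Stability gives $r\ge2$. By the maximality of $T$, the point $P_i$ is not a base point of $E_i=H^0(C_i,\omega_{C_i})$. We have $\E_0=\bigoplus E_i$ and $\Pic^0(C_0)=\prod\Pic^0(C_i)$.

Near $P_i$ the family is $\sigma_i\sigma_i'=s^{n_i}$, where $\sigma_i$ is a coordinate on $C_i$. Cut the fibres along small fixed circles $|\sigma_i|={\rm const}$, and replace each part near $C_i$ by the outside of that circle in the $\sigma_i$-sphere. This gives a family of nodal curves of genus zero. It has a meromorphic function $k$ whose only pole is a simple pole along $P$. For $s\ne0$ this function identifies the fibre with $\bP^1$, and $k^{-1}$ is a local parameter at $P$ for all $s$.

Let $p_i(s)$ be the value of $k$ at $\sigma_i=\infty$. Let $m_i\ge1$ be the order of $k-p_i$ along the $\sigma_i$-sphere in the central fibre. For a large constant $c$ put
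$$
\rho_i=c\,s^{m_i},\qquad \z_i=(k-p_i)/\rho_i .
$$
The functions $\z_i$ converge locally uniformly on $\sigma_i\ne0$. The limit vanishes at infinity and is not identically zero. By Hurwitz's theorem it is univalent, so it is a non-zero multiple of $1/\sigma_i$. In particular, the values of $\z_i$ on the $i$-th sphere eventually cover any given disc. Since $k$ is injective,
\begin{equation}\label{sep}
\rho_i/(p_i-p_l)\to0,\qquad l\ne i .
\end{equation}

Thus $C_s$ is the union of the planar domain $\{|\z_i|\ge1\hbox{ for all }i\}\ni P$ and of surfaces $\Sigma_i$ bounded by the circles $S_i=\{|\z_i|=1\}$. As $c$ is large, $\z_i$ remains a coordinate on $\Sigma_i$ down to $|\z_i|=1/3$. We have an orthogonal decomposition $H_1(C_s)=\bigoplus H_1(\Sigma_i)$. Write $Q_i$ for the cup product on the $i$-th summand of cohomology. For closed forms, Stokes' formula gives
\begin{equation}\label{bil}
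\int_{\Sigma_i}\alpha\wedge\beta=Q_i(\alpha,\beta)+\oint_{S_i}\Bigl(\int\alpha\Bigr)\beta .
\end{equation}

Cycles on $C_0$ that avoid the nodes span $H_1(\Pic^0(C_0),\bC)\subset H_1(C_s,\bC)$. Let $\mathfrak a$ be the subspace on which all antiholomorphic forms of the normalization of $C_0$ have zero periods. It has dimension $g$ and contains the vanishing cycles. It is preserved by all endomorphisms of $\Pic^0(C_0)$, in particular by $e$ and by the projections to the factors $\Pic^0(C_i)$.

A form in $\E_0$ with zero $\mathfrak a$-periods has no residues and has an antiholomorphic class, so it is zero. Hence every $\omega_0\in\E_0$ extends to a unique holomorphic section $\omega$ of $\E$ with constant $\mathfrak a$-periods. We call it the \emph{normalized extension} of $\omega_0$. In the resulting trivialization of $\E$ the projector $e$ is constant, and so are $\V$, $\W$ and $T_0X$.

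Put
$$
M_n(\omega)=\frac1{2\pi i}\oint_{|k|\gg1}k^n\omega,\qquad
v_{i,n}(\omega_0)=\frac1{2\pi i}\oint_{S_i}\z_i^n\omega_0 .
$$
The functionals $M_1,\dots,M_\nu$ lie in $T_0X$. The functional $v_i:=v_{i,1}\in E_i^*$ is evaluation at $P_i$, so it is not zero.

For a function $G$ on $S_l$, let $\|G\|_l$ be its $L^2$-norm for the normalized measure. Let $G_l^+$ and $G_l^-$ be the parts of its Laurent series with non-negative and negative powers of $\z_l$.

\begin{lem}\label{est}
Let $\omega$ be the normalized extension of $\omega_0\in E_i$, and suppose that it vanishes at $P$ to order at least $n\ge0$ for all $s$. Put $G=\z_i^{n+2}\,\omega/d\z_i$ and $\kappa=v_{i,n+1}(\omega_0)$. Then all norms $\|G\|_l$ are bounded, $G_l^+\to\kappa$ uniformly on $S_l$, and
\begin{equation}\label{lead}
\rho_i^{-n-1}M_{n+1}(\omega)=G(P)\to\kappa .
\end{equation}
\end{lem}
{\it Proof.} Let $l\ne i$. The $\mathfrak a$-periods of $\omega$ on $\Sigma_l$ are zero. So its class there comes from $H^1(C_l)$ and is antiholomorphic on the normalization. Hence $\sqrt{-1}\,Q_l(\omega,\bar\omega)\le0$.

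Write $\int\omega=\sum a_m\z_l^m$ near $S_l$, and apply (\ref{bil}) to $\omega,\bar\omega$ on the part of $\Sigma_l$ bounded by $|\z_l|=1/2$. As in the classical area theorem, we get
$$
\sum_{m>0}m\,4^m|a_{-m}|^2\le\sum_{m>0}m\,4^{-m}|a_m|^2 .
$$
Therefore $F=\omega/d\z_l$ satisfies $\|F_l^-\|_l\le\|F_l^+\|_l$. By (\ref{sep}), on $S_l$ we have $G=c_l(s)(1+o(1))F$ uniformly, with $c_l(s)\ne0$. So, for small $s$,
\begin{equation}\label{area}
\|G\|_l\le2\|G_l^+\|_l,\qquad l\ne i .
\end{equation}

The function $G$ is holomorphic in the planar domain, including $P$. By Cauchy's formula it equals $G(P)+\sum_lG_l^-$ there. Moreover, $|G_l^-|\le\|G\|_l/(|\z_l|-1)$, and $|\z_l|\to\infty$ on the other circles. Hence, on every $S_l$,
\begin{equation}\label{cauchy}
G_l^+=G(P)+o(1)\sum_{l'}\|G\|_{l'} .
\end{equation}
On $S_i$ the function $G$ converges uniformly, and its mean value tends to $\kappa$. So (\ref{cauchy}) for $l=i$ gives $G(P)=\kappa+o(1)(1+\sum\|G\|_{l'})$. Together with (\ref{area}) and (\ref{cauchy}) for $l\ne i$, this shows that the sum of the norms is bounded. The remaining assertions follow.

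\subsection{Splitting of the abelian subvariety}

We now identify $X_0$ with its isogenous image in $\Pic^0(C_0)$, and denote by $X_i$ its projection to $\Pic^0(C_i)$.

\begin{lem}\label{split}
All $m_i$ are equal to $m=\ord_D\Delta$, and $X_0=\prod X_i$.
\end{lem}
{\it Proof.} Regard $M_1,M_2$ as $s$-dependent vectors of the constant space $T_0X_0\subset\bigoplus E_i^*$. Apply Lemma \ref{est} with $n=0$. Since $M_0=0$ and $(k-p_i)^2\omega=\rho_iG\,dk$, we obtain
\begin{equation}\label{mom}
M_1|_{E_i}=\rho_i(v_i+o(1)),\qquad
(M_2-2p_iM_1)|_{E_i}=O\Bigl(|\rho_i|\sum_l|\rho_l|\Bigr).
\end{equation}
The first formula shows that $m=\min m_i$, that every $X_i$ is non-zero, and that $\ell$ is spanned at $s=0$ by $\sum_{m_i=m}v_i$. By Lemma \ref{gen}(ii), this vector has non-zero projection to each $X_i$. So all $m_i=m$, and we write $\rho_i=\rho$.

Suppose that $X_i$ and $X_l$, with $i\ne l$, have surjections $a$ and $b$ onto the same simple abelian variety. By Lemma \ref{gen}(i), the differentials of the two resulting maps from $X_0$ have the same kernel. So there is a fixed linear map $\lambda$ with $db(\xi_l)=\lambda\,da(\xi_i)$ for all $\xi=(\xi_1,\dots,\xi_r)\in T_0X_0$. Take
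$$
\xi=\frac{M_2-2p_iM_1}{\rho\,(p_l-p_i)} .
$$
By (\ref{sep}) and (\ref{mom}), $\xi_i\to0$ and $\xi_l\to2v_l$. Hence $db(v_l)=0$, contrary to Lemma \ref{gen}(ii).

Thus the $X_i$ have no simple factors in common. It follows that $\dim X_0\ge\sum\dim X_i$, and the lemma is proved.

\medskip
By this lemma, $H_1(X)\subset H_1(C_s)$ is the sum of its intersections with the $H_1(\Sigma_i)$. The same is then true of its orthogonal complement. Therefore $\V_0=\bigoplus V_i$ and $\W_0=\bigoplus W_i$, where $E_i=V_i\oplus W_i$, and
\begin{equation}\label{orth}
Q_l(\beta,\omega)=0\qquad\hbox{for all } l,\quad \beta\in\V_s,\quad \omega\in\W_s .
\end{equation}

\begin{lem}
The inequality (\ref{key}) holds.
\end{lem}
{\it Proof.} The normalized extensions $\omega$ of the forms $\omega_0\in W_i$, $i=1,\dots,r$, generate $\W$. They vanish at $P$ to order at least $\nu$, so Lemma \ref{est} applies with $n=\nu$. By (\ref{lead}), it suffices to show that $\kappa=0$ for each of them.

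Choose $l\ne i$. The functional $v_l$ is non-zero and kills $W_l$, so there is $\beta_0\in V_l$ with $v_l(\beta_0)\ne0$. Let $\beta$ be its normalized extension. As $\beta\wedge\omega=0$, formulas (\ref{bil}) and (\ref{orth}) give
$$
\oint_{S_l}\Bigl(\int\beta\Bigr)\omega=0 .
$$
On $S_l$ a suitable primitive of $\beta$ tends to $b_1\z_l^{-1}+b_2\z_l^{-2}+\cdots$, with $b_1\ne0$. By Lemma \ref{est},
$$
c_l(s)\,\omega=(\kappa+G_l^-+o(1))\,d\z_l
$$
in $L^2(S_l)$, and $G_l^-$ is bounded. The product of two series in negative powers has no residue. In the limit we get $b_1\kappa=0$. The lemma is proved.

\medskip\noindent
{\it Proof of Theorem \ref{geo}.} The second class in (\ref{h}) is nef and $h\cdot\gamma=0$. Hence
$$
0\le\bigl((\nu+1)\Delta-\Delta'\bigr)\cdot\gamma
=\sum_D\bigl((\nu+1)\ord_D\Delta-\ord_D\Delta'\bigr)\,D\cdot\gamma .
$$
All numbers $D\cdot\gamma$ are non-negative, so by (\ref{key}) no term of the sum is positive. By Lemma \ref{num}, some component of $\Delta$ has $D\cdot\gamma>0$, and its term is negative. This contradiction proves the theorem.

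\section{Abelian solutions and Jacobians}

\subsection{The spectral curve of a solution}

Let $X$ and $u$ be as in Theorem \ref{main}. Then $X$ is simple, so $\bC U$ is Zariski dense in it and the divisor of $\tau$ is ample. Passing to an isogenous quotient, we may assume that $\Lambda$ is the maximal lattice for which the monodromy relations hold.

In this situation \cite[Theorem 1.1]{KS1} provides an integral projective curve $\G$, a smooth point $P$, an injective homomorphism $\iota\colon X\to J(\G)$ to the generalized Jacobian, and a torsion-free rank one sheaf $\F$ with $\chi(\F)=0$, such that
\begin{equation}\label{ks}
u=-2\p_x^2\ln\widehat\tau\bigl(x,y,t\mid\G,P,\iota(z)\otimes\F\bigr).
\end{equation}
Here $\widehat\tau$ is the KP tau-function. It vanishes when the twist of the sheaf by $\exp(xU_1+yU_2+tU_3)$ lies on the theta divisor $\Theta$ of the compactified Jacobian. This Cartier divisor is ample \cite{So}, and it contains no orbit of the flow $U_1$ \cite[Proposition 8.6]{SW}.

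\begin{lem}\label{fix}
The one-parameter subgroups of $J(\G)$ generated by $U_1-d\iota(U)$ and by $U_2-d\iota(V)$ fix $\F$.
\end{lem}
{\it Proof.} Let $\xi$ be either vector. Choose $z$ with $\tau(z,0,0)\ne0$, and put $\F_s=\exp(s\xi)\otimes\iota(z)\otimes\F$. Comparing poles in (\ref{ks}), we see that $\exp(xU_1)\otimes\F_s\in\Theta$ if and only if $\tau(z+Ux,0,0)=0$. So there is $\epsilon>0$ such that this happens for no $s\in\bC$ and $|x|<\epsilon$.

If a limit point of the $\F_s$ lay on $\Theta$, Hurwitz's theorem would put its whole $U_1$-orbit in $\Theta$, which is impossible. Thus $s\mapsto\F_s$ is a bounded entire map into the affine complement of $\Theta$, and it is constant.

\medskip\noindent
{\it Proof of the first part of Theorem \ref{main}.} Let $\G'={\rm Spec}\,{\cal E}nd(\F)$. This is a partial normalization of $\G$, and $\F$ is a direct image from it. A line bundle that fixes $\F$ is trivial on $\G'$. Let $C$ be the normalization of $\G$ and $j\colon X\to J(C)$ the induced homomorphism. Its kernel is finite, since the kernel of $J(\G)\to J(C)$ is affine. By Lemma \ref{fix}, $dj(U)=U_1$ and $dj(V)=U_2$. By Theorem \ref{geo}, $j$ is an isogeny and $C$ has genus $d$.

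Suppose that $\G'$ is singular. Then $C\to\G'$ factors through a curve $\G_1$ with exactly one node or one ordinary cusp. The quotient of $J(\G_1)$ by the image of $X$ is $\bC^*$ or $\bC$, respectively. Composing with the Abel map, we get a function $f$ on $C$ such that $d\ln f$, respectively $df$, is a non-zero section of $\omega_{\G_1}$.

In the cuspidal case $f$ has degree one, which is impossible. In the nodal case $f$ has a single zero and a single pole. By the Riemann--Hurwitz formula it has at most $2d$ other critical values, one of which can be scaled to $1$. The curve $C$ is then defined over a field of transcendence degree at most $2d-1$, contrary to (ii).

So $\G'=C$, the sheaf $\F$ comes from a line bundle on $C$, and (\ref{ks}) becomes (\ref{kr}).

\medskip\noindent
{\bf Remark.} By \cite[Theorem 1.1(B)]{KS1}, formula (\ref{ks}) without the variable $t$ also holds if, instead of the KP equation, one assumes that $(\p_y-\p_x^2+u)\Psi=0$ has a solution $\Psi=e^{px+Ey}\tau_A/\tau$. Here $\tau_A$ and $\tau$ are theta-functions of $Ux+Vy+z$ with the same $a_\lambda$ and without common components. So the proof also extends the flex case of Welters' conjecture to all levels, under (i) and (ii).

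\medskip\noindent
{\it Proof of Corollary \ref{cor}.} No divisor in $X$ is invariant under $\bC U$. Near a general pole we can therefore expand the solution as $a(x-q)^{-m}+b(x-q)^{1-m}+\cdots$. The two most singular terms of (\ref{kp}) give $m=2$, $a=2$ and $b=0$.

Let $\tau$ be a theta-function of the reduced polar divisor of $f$. Then $f+2\p_U^2\ln\tau$ is holomorphic on $X$, hence constant. Multiplying $\tau$ by the exponential of a quadratic form makes this constant zero, and Theorem \ref{main} applies. Finally, a very general $X$ has $\End X=\bZ$ and $\mu=d(d+1)/2$. For $d\ge4$ this exceeds both $2d$ and $3d-3$.

\subsection{Sharpness}

Let $d\ge7$. As in \cite{DP}, we use covers of an elliptic curve $E$. Take consecutive points $x_1,\dots,x_{2d-1}$ on a short segment in $E$, and three copies of $E$. Glue copies 2 and 3 crosswise along $[x_1,x_2]$ and $[x_3,x_4]$. Glue copies 1 and 2 along $[x_4,x_5],[x_6,x_7],\dots,[x_{2d-2},x_{2d-1}]$. This gives a triple cover $C\to E$ of genus $g=d+1$, totally ramified at a point $P$ over $x_4$.

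Let $X$ be the Prym variety of the cover. The pullback of the differential of $E$ has a zero of order exactly two at $P$. So $U_1,U_2\in T_0X$ and $U_3\notin T_0X$. Take $E$ and the $x_i$ very general, so that $C$ has $2d-1$ moduli.

If $X$ had fewer moduli, some non-isotrivial family of these curves would have relative irregularity at least $g-1$. Xiao's upper bound $(5g+1)/6$ for the relative irregularity \cite{Xi} excludes this for $g\ge8$. Hence $\mu(X)=2d-1$.

Consider the $2d-4$ arcs $[x_i,x_{i+1}]$ that do not contain $x_4$. Add four arcs, from $x_1$ to $x_3$ and from $x_5$ to $x_{2d-1}$, which otherwise avoid the segment and go once around one of the two basic cycles of $E$. Each of these arcs lifts to a vanishing cycle. The first $2d-4$ cycles form two chains of even length. Modulo these, the last four are the differences of the basic cycles on adjacent copies of $E$. So the $2d$ cycles form a basis of $H_1(X,\bQ)$, and their intersection graph is connected.

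An endomorphism of $X$ commutes with a power of each of the corresponding transvections. It therefore has each cycle as an eigenvector, with equal eigenvalues for intersecting cycles. Hence $\End X=\bZ$.

Restricting $Z$ in (\ref{kr}) to $X$ gives a solution that is abelian in $x$ and $y$. If the conclusion of Theorem \ref{main} held for it, its $t$-flow would be a translation by some $W\in T_0X$. Since $X+\bC U_3=J(C)$, the theta divisor of $J(C)$ would be invariant along $U_3-W\ne0$, which is false. The proof of Theorem \ref{main} is complete.

\section{The case of abelian surfaces}

D'Hoker and Phong \cite{DPh} wrote the spectral curves of the elliptic Calogero--Moser system by applying a polynomial in $k+\p_z$ to the Jacobi theta-function. We apply such a polynomial to a pair of genus two theta-functions. Their two common zeros become a single point on a quotient surface, and this point serves as $P$.

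\subsection{Construction of the curves}

Let $\vartheta$ be the Riemann theta-function of a $2\times2$ period matrix $\Pi$. Let $\eta=(\frac12,0)$, and put
$$
A=\bC^2/(\bZ^2+\bZ\eta+\Pi\bZ^2),\qquad \f(z)=(\vartheta(z),\vartheta(z+\eta)).
$$
Write a period of $A$ as $\lambda=\lambda_0+\Pi m$ with $\lambda_0$ real. Then $\f(z+\lambda)=e^{-2\pi i\,m\cdot z}M_\lambda\f(z)$, where $M_\lambda$ is a constant invertible matrix. We uniformize $\Pic^0(A)$ by sending $U\in\bC^2$ to the flat bundle with multipliers $e^{2\pi i\,m\cdot U}$.

For a monic polynomial $c$ of degree $n$ consider the equations
\begin{align}
c(k+\p_U)\f(z)&=0, & (z,k)&\sim(z+\lambda,\;k+2\pi i\,m\cdot U),\label{CM}\\
c(we^{\p_U})\f(z)&=0, & (z,w)&\sim(z+\lambda,\;we^{2\pi i\,m\cdot U}).\label{RS}
\end{align}
Each is a pair of scalar equations, invariant under the identification shown. Each therefore defines a subscheme $C_c$ of a $\bP^1$-bundle over $A$.

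Call $(\Pi,U)$ \emph{good} for (\ref{CM}) if $\f$ has a single zero $z_0$ on $A$, this zero is simple, and the curve $\G=\{\f\wedge\p_U\f=0\}\subset A$ is smooth. For (\ref{RS}) use the curve $\G=\{\f(z)\wedge\f(z+U)=0\}$ instead. In both cases $\G$ is a divisor of type $(1,2)$, so it is connected of genus 3. For $n=1$ the projection $C_c\to\G$ is an isomorphism.

\begin{lem}\label{good}
Under the assumption of part (a), respectively (c), of Theorem \ref{surf}, there is an isogeny $X\to\Pic^0(A)$ that turns $U$ into a good vector for (\ref{CM}), respectively (\ref{RS}).
\end{lem}
{\it Proof.} Suppose first that $A$ is simple. The theta divisor is then a curve of genus two. It meets its translate by $\eta$ in two distinct Weierstrass points, so $\f$ has one simple zero on $A$. The map $U\mapsto\f\wedge\p_U\f$ is linear and injective. Its image is thus the whole pencil of type $(1,2)$, whose general member is smooth \cite{Ba}, \cite[\S10.1]{BL}.

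So the good pairs for (\ref{CM}) form a non-empty open set. The group $\Sp_4(\mathbb R)$ is transitive on the pairs $(\Pi,\bC U)$, and $\Sp_4(\bQ)$ is dense in it. This gives the first assertion.

Now take $\Pic^0(A)$ isogenous to $X$ and admitting a good direction $U'$. Since $s^{-1}\f(z)\wedge\f(z+sU')\to\f\wedge\p_{U'}\f$, the points of $\Pic^0(A)$ that are good for (\ref{RS}) form a non-empty Zariski open set. It contains a non-zero multiple of the image of $U$, and we multiply the isogeny by that integer. The lemma is proved.

\begin{lem}\label{curve}
Let $(\Pi,U)$ be good. For $c$ in a non-empty open set, $C_c$ is a smooth connected curve of genus $3n$ whose class in $A$ is $n[\G]$. The function $k$ has one simple pole $P$ on it. In the case (\ref{RS}), $w$ has one simple zero $P_-$ and one simple pole $P_+$. Distinct $c$ give distinct subschemes.
\end{lem}
{\it Proof.} Let $c(k)=\prod(k-p_i)$, and let $z$ range over a compact neighborhood of a fundamental domain. Fix a large $R$.

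In the region where all $|k-p_i|\ge R$, including $k=\infty$, equation (\ref{CM}) divided by $c(k)$ reads $\f(z)+O(1/R)=0$. So there $C_c$ is the graph of a holomorphic function $z(k)$ close to $z_0$.

In the region $|k-p_i|\le2R$, divide the equation by $\prod_{l\ne i}(k-p_l)$. As the distances between the roots tend to infinity, it tends to $(k-p_i+\p_U)\f=0$, which cuts out a piece of $\G$ transversally.

So, for roots far apart, $C_c$ is a sphere in which $n$ discs have been replaced by small deformations of $\G$ minus a disc. This gives the smoothness, the genus and the class.

For (\ref{RS}) take $0<|p_1|\ll\cdots\ll|p_n|$, and put $p_0=0$, $p_{n+1}=\infty$. For $R|p_i|\le|w|\le|p_{i+1}|/R$, the normalized equation is close to $\f(z+iU)=0$. For $1/(2R)\le|w/p_i|\le2R$, it is close to $(we^{\p_U}/p_i-1)\f(z+(i-1)U)=0$. The same conclusions follow.

Finally, a non-zero polynomial of degree $n'$ in (\ref{CM}) forces $z=z_0-n'U/k+O(k^{-2})$ near $k=\infty$. In (\ref{RS}) it forces $z=z_0-n'U$ at $w=\infty$, and in our situation $U$ is not a torsion point. So the difference of two distinct monic polynomials of degree $n$ cannot give an equation that holds on $C_c$. The lemma is proved.

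\subsection{The integrals of motion}

{\it Proof of Theorem \ref{surf}.} Let $j$ be the composition $X\to\Pic^0(A)\to J(C_c)$. The class $n[\G]$ is ample. So $j$ has finite kernel, and $j^*\Theta$ is $n$ times a fixed polarization.

On $C_c$ the function $k$ has one simple pole and the periods $2\pi i\,m\cdot U$. This says that $U_1=\pm dj(U)$. Likewise, $w$ is a meromorphic section of the flat bundle $j(U)$ with divisor $P_--P_+$. Changing the sign of $j$ if necessary, we get the conditions in (a) and (c).

An abstract pointed curve has only countably many maps to $A$ that take a given marked point to $z_0$. Such a map determines $k$ up to an additive constant, and $w$ up to a factor. By Lemma \ref{curve}, the pointed curves therefore have $n-1$ moduli. This proves (a) and (c).

Suppose that $(c,\z)$ and $(c',\z')$ give the same divisors $\TC_y$ for all $y$. The ratio of the two theta-functions is the exponential of a quadratic polynomial, so the potentials differ by a constant. Let $\cal R$ be the ring of operators $\sum_{i\le r}a_i(z,y)\p_U^i$, with coefficients meromorphic on $X\times\bC$, that commute with $\p_y-\p_U^2+u$. The two top terms of the commutator give
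$$
\p_Ua_r=0,\qquad \p_ya_r=2\p_Ua_{r-1}.
$$
Since $\bC U$ is Zariski dense, $a_r$ is independent of $z$. Then $a_{r-1}$ has no poles in $z$, so it is also independent of $z$, and $a_r$ is constant. Hence the operators of order at most $r$ in $\cal R$ form a space of dimension at most $r+1$.

Krichever's construction \cite{Kr77} embeds the affine rings of $C_c\setminus P$ and $C_{c'}\setminus P$ in $\cal R$, taking pole order to order. By the Riemann--Roch theorem both have finite codimension, and so does their intersection. This intersection identifies the two pointed curves. It also identifies the two Baker--Akhiezer functions, which are its normalized common eigenfunctions.

Comparing their pole divisors for all $z$ and $y$, we get $j=j'$, $U_2=U_2'$ and $\z=\z'$. The first equality shows that the two maps to $A$ agree, so $k'=k+a$ with a constant $a$. Since $U_2'=U_2+2aU_1$, we have $a=0$. By Lemma \ref{curve}, $c=c'$.

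For general $\z$ the divisor $\TC_0$ is reduced. The jet of order $r$ in $y$ of $\TC_y$ determines the jet of the same order of $\p_xu$, and hence that of the coefficient $w$ in (\ref{cm}). Equation (\ref{cm}) then determines the jet of $\TC_y$ of order $r+2$. So the position and the velocity at $y=0$ determine the trajectory. The theorem is proved.

\end{document}
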